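# Cutting algebraic curves into $O(n^{4/3+\varepsilon})$ pseudo-segments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ algebraic plane curves of bounded degree can be cut into $O(n^{4/3+\varepsilon})$ pseudo-segments. The exponent $4/3$ is optimal. The best previous exponents were $3/2$ in general (Sharir and Zahl) and $13/9$ for circles and parabolas (Chan and Zheng).

## 1. Introduction

Jordan arcs are *pseudo-segments* if any two meet at most once, and cross where they meet. Tamaki and Tokuyama [TT] began the study of cutting curves into pseudo-segments. The best known upper bounds for $n$ curves are:

- $O(n^{3/2})$ for pseudo-circles and pseudo-parabolas, by Janzer, Janzer, Methuku and Tardos [JJMT], sharpening Marcus and Tardos [MT];
- $O(n^{13/9+\varepsilon})$ for circles and for parabolas, by Chan and Zheng [CZ];
- $O_D(n^{3/2}\log^{O_D(1)}n)$ for algebraic curves of degree at most $D$, by Sharir and Zahl [SZ].

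We determine the exponent for algebraic curves of every degree.

**Theorem 1.** *Let $\varepsilon>0$. Any $n$ real algebraic plane curves of degree at most $D$, no two sharing a component, can be cut at $O_{D,\varepsilon}(n^{4/3+\varepsilon})$ points into $O_{D,\varepsilon}(n^{4/3+\varepsilon})$ Jordan arcs, any two of which meet at most once, and transversally.*

The lower bound $\Omega(n^{4/3})$ of [TT] holds for every $D\ge2$. Take $n$ points $(a,b)$ and $n$ lines $b=ua+v$ with $\Omega(n^{4/3})$ incidences. Each incidence makes $y=(x-a)^2+b$ tangent to $y=ux+v-u^2/4$ at $x=a+u/2$. Lowering the parabolas slightly creates $\Omega(n^{4/3})$ non-overlapping lenses, each of which needs its own cut.

**Corollary 2.** *For curves as in Theorem 1:*

1. *They have $O(m^{2/3}n^{2/3}+m+n^{4/3+\varepsilon})$ incidences with any $m$ points.*
2. *There are $O(n^{4/3+\varepsilon})$ pairs $(p,\ell)$ such that two of the curves are smooth at $p$ with tangent line $\ell$.*
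3. *If no curve contains a vertical line, every level of the arrangement has complexity $O(n^{14/9+\varepsilon})$.*

For $m=n$, part 1 is sharp up to $n^\varepsilon$. Even for circles, the previous exponent was $61/45$ [CZ]. Part 2 is also sharp up to $n^\varepsilon$, and over $\mathbb R$ it improves the exponent $3/2$ of Ellenberg, Solymosi and Zahl [ESZ]. Part 3 improves the exponent $5/3$ of [SZ].

**Outline.** Suppose there are too many non-overlapping lenses. We pass to a *rigid* subset, which maximizes a density of Szemerédi–Trotter type (Section 4). We then build a tree of rigid sets on nested intervals (Section 5). On such an interval many curves are nearly vertical translates of one another, so the problem is approximately a planar incidence problem. Together with rigidity, this forces the interval lengths to decrease doubly exponentially (Section 6). A counting argument shows that they cannot (Section 7).

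**Sources of ideas.** The reduction to lens packings is from [TT]. The colouring in Section 2 is related to the study of rich lenses in [ERSZ]. For parabolas, a form of Lemma 6 appears in [CZ]. Iterating a planar approximation over many scales is in the spirit of [BCT, PS], and [FOP] connects planar incidences with the Heisenberg geometry that underlies tangencies. Lemma 12 uses dependent random choice. The count in Section 7 is modelled on Kaufman's projection argument [Ka].

## 2. Contacts and the main proposition

Implied constants may depend on $D$ and $\varepsilon$. For a bounded interval $W$, let $\lambda W$ be the closed concentric interval of length $\lambda|W|$. A complex number lies *over* $W$ if its real part is in $W$. We write $\mathbb D(z,\rho)$ for the open disc.

Call an analytic function $u$ *tame* if $P(z,u(z))=0$ for a nonzero polynomial $P$ of degree $O_D(1)$. We use the following standard facts.

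- Boundedly many arithmetic operations, differentiations, compositions and inversions preserve tameness.
- A nonconstant tame function on a connected domain takes each value $O(1)$ times, with multiplicity.
- If $u\not\equiv0$, there is a set $Z(u)\subset\mathbb C$ of size $O(1)$, containing the zeros of $u$, such that $u$ continues analytically and without zeros along every path avoiding $Z(u)$. Take the zeros of the discriminant and of the two extreme coefficients of the minimal polynomial. Put $Z(0)=\emptyset$.

**Lemma 3.** *Let $u$ be tame and holomorphic on $\mathbb D(z,\rho)$.*

*(a) If $u$ has no zeros there, then $|u'(z)|\lesssim|u(z)|/\rho$, and $u(w)/u(z)=\exp O(|w-z|/\rho)$ on $\mathbb D(z,\rho/2)$.*

*(b) If $0<\sigma\le\rho/2$, then $\sup_{\mathbb D(z,\rho/2)}|u|\le(\rho/\sigma)^{O(1)}\sup_{\mathbb D(z,\sigma)}|u|$.*

*Proof.* By Bloch's theorem, the image of $\log u$ contains a disc of radius $\gtrsim\rho|u'(z)/u(z)|$. This radius is $O(1)$, since otherwise $u$ would take some value too often. Applying this estimate at nearby points and integrating proves (a). For (b), write $u=Up$, with $U$ zero-free and $p$ a polynomial of bounded degree. The inequality holds for $p$, and (a) applies to $U$. ∎

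An *arc* is a real function $f$ on an open interval $\operatorname{dom}f$ that satisfies a polynomial equation of degree at most $D$ and extends holomorphically to the strip over $\operatorname{dom}f$. In a *family* of arcs, no two agree on an interval.

Let $\theta=\theta(D)>0$ be small enough for Lemmas 6 and 7. For a compact interval $I$, possibly a point, define the thin rhombus
$$\Diamond I=\{x+iy:\ [x-|y|/\theta,\ x+|y|/\theta]\subset I\}.$$
A *contact* is a triple $e=(f_e,g_e,I_e)$, where $f_e,g_e$ are distinct arcs defined on $I_e$, such that
$$h_e=g_e-f_e$$
has at least two zeros in $\Diamond I_e$, with multiplicity. Lenses and tangencies are contacts. Let $x_e$ be the midpoint of $I_e$.

A *packing* is a set of contacts such that, on each arc, their intervals are pairwise disjoint. Two arcs share $O(1)$ contacts of a packing. Let $T(n)=O(n^2)$ be the largest size of a packing in a family of at most $n$ arcs.

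Cutting an arc at finitely many points divides it into open *pieces*. A contact is *uncut* if its interval lies in a piece of each of its two arcs.

Alon [Al], following Tardos and Kaiser, proved the following. A finite family of unions of $d$ closed intervals, with at most $\nu$ pairwise disjoint members, can be pierced by $2d^2\nu$ points. Place the domains of the arcs disjointly on a line, and apply this to the finitely many inclusion-minimal contacts. We obtain:
$$\text{$n$ arcs can be cut at $8T(n)$ points so that no contact is uncut.}\tag{1}$$

**Theorem 4.** $T(n)=O_{D,\varepsilon}(n^{4/3+\varepsilon})$ *for every $\varepsilon>0$.*

This implies Theorem 1. Rotate, if necessary, so that no curve contains a vertical line. Cut each curve above the real parts of the zeros of the leading coefficient and discriminant, in $y$, of its square-free equation. Each curve becomes $O(1)$ arcs and $O(1)$ points. Now apply (1).

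**Proposition 5.** *Let $\delta>0$ and $n\ge n_0(D,\delta)$. Let $F\sqcup G$ be a family of at most $n$ arcs, coloured with $K$ colours and cut into $N$ pieces. Suppose no contact between two arcs of the same colour is uncut. Then every packing $E$ of uncut contacts with $f_e\in F$ and $g_e\in G$ satisfies*
$$|E|\le n^\delta(Kn^{4/3}+N).$$

*Proof of Theorem 4 from Proposition 5.* Suppose $\alpha=\limsup\log T(n)/\log n>4/3$. Fix $0<\kappa<\alpha-4/3$. Divide the arcs evenly into $K=\lceil n^\kappa\rceil$ colour classes and apply (1) to each. This gives $N\le n+8KT(\lceil n/K\rceil)$ pieces.

All but $N$ contacts of any packing are uncut. Some bipartition $F\sqcup G$ separates the two arcs of at least half of the uncut ones. Hence $T(n)\le N+2n^\delta(Kn^{4/3}+N)$. As $\delta$ is arbitrary,
$$\alpha\le\max\{\kappa+4/3,\ \kappa+(1-\kappa)\alpha\}<\alpha,$$
a contradiction. ∎

## 3. Two lemmas about contacts

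**Lemma 6.** *There are constants $N_0,\Lambda_0$ with the following property. Let $(f_i,g,I_i)$ be $N_0$ contacts, with distinct $f_i$ and pairwise disjoint $I_i\subset W$. Suppose every $f_i$ is defined on $\Lambda_0W$. Then some $f_i-f_j$, $i\ne j$, has a zero in the disc with diameter $\Lambda_0W$.*

*Proof.* Suppose not. The values $t_i$ of the $f_i$ at the centre of $W$ are then distinct. If $N_0$ is large in terms of $M$, we can select and relabel $t_0,\dots,t_M$ so that $|t_{i+1}-t_0|\le|t_i-t_0|/100$ for $i\geq1$. To do so, divide the convex hull into $1000$ equal parts, keep the most populated part, record the endpoint of the hull farther from it, and repeat.

Put $u=g-f_0$ and $v_i=f_i-f_0$. By Lemma 3(a), on $\Diamond I_i$ we have
$$v_i=(1+O(1/\Lambda_0))(t_i-t_0),\qquad |v_i'|\lesssim\frac{|t_i-t_0|}{\Lambda_0|W|}.$$
Since each $u-v_i$ has a zero in $\Diamond I_i$, the function $u$ is not constant. Discard the $O(1)$ indices for which $uu'$ has a zero over $I_i$. For the others, Lemma 3(a) shows that $u(z)/u(\operatorname{Re}z)$ and $u'(z)/u'(\operatorname{Re}z)$ are $1+O(\theta)$ on $\Diamond I_i$.

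Let $z_1,z_2\in\Diamond I_i$ be two zeros of $u-v_i$. The average of $u'-v_i'$ on $[z_1,z_2]$ vanishes, also when $z_1=z_2$. Since $u'$ has constant sign on $I_i$, some $x_i$ between $\operatorname{Re}z_1$ and $\operatorname{Re}z_2$ satisfies $|u'(x_i)|\lesssim|t_i-t_0|/(\Lambda_0|W|)$. Since $u$ is monotone on $I_i$, we also have $u(x_i)/(t_i-t_0)\in[1/2,2]$.

For large $\Lambda_0$, the points $x_i$ therefore lie in
$$\{x\in W\cap\operatorname{dom}g:\ |W||u'(x)|\le|u(x)|\}.$$
This set has $O(1)$ components, and $|u|$ varies by a factor of less than $3$ on each. The $x_i$ thus lie in distinct components, which is impossible for large $M$. ∎

We shall use *median lists*. Given $O(n)$ real numbers, we can assign to each a list of $O(\log n)$ numbers so that any two have a common list element lying weakly between them. Take the ancestors of each number, including itself, in a balanced search tree.

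**Lemma 7.** *Given a family of at most $n$ arcs and $x_0\in\mathbb R$, we can assign $O(\log^2n)$ positive "radii" to each arc so that the following holds. For every contact $(f,g,I)$ with $x_0\notin I$, some $x\in I$ has $|x-x_0|$ within a constant factor of a radius of $f$ or of $g$.*

*Proof.* Take $x_0=0$. We treat $I\subset(0,\infty)$; the other side is symmetric.

First assign to $f$ the nonzero moduli of the points of $Z(f)$ and of the finite endpoints of its domain. They divide $\mathbb C\setminus\{0\}$ into $O(1)$ annuli. Put $d=D!$. On each annulus whose positive real part lies in $\operatorname{dom}f$, analytic continuation gives a Laurent series $f(w^d)=\sum_ja_j(f)w^j$ with real coefficients.

Let $J$ be the constant determined below. For each $|j|\le J$, form median lists for all the coefficients $a_j(f)$. Also assign to $f$ every $\rho^d$ such that
$$|a_i(f)-c|\rho^i=|a_j(f)-c'|\rho^j\neq0,$$
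where $i\ne j$ and $c,c'$ are on the respective lists.

Let $z_1,z_2$ be two zeros witnessing a contact, and put $w_k=z_k^{1/d}$. Then $|\arg w_k|\le\theta$, and every number between $|z_1|$ and $|z_2|$ is comparable to a point of $I$. Let $R$ be a large constant. We may assume that
$$\psi(w)=(g-f)(w^d)=\sum_ja_jw^j$$
is holomorphic for $\min|w_k|/(10R)<|w|<10R\max|w_k|$, since otherwise a radius of the first kind suffices.

Put $M(\rho)=\max_{|w|=\rho}|\psi|$ and $M_k=M(|w_k|)$. Factoring out the zeros and using Lemma 3(a) gives $M(R^{\pm1}|w_k|)\le R^JM_k$, where $J$ depends only on $D$. By Cauchy's estimate,
$$|a_j||w_k|^j\le R^{J-|j|}M_k.$$
Call $j$ *active* if $|a_j||w_k|^j>M_k/R$ for $k=1$ or $k=2$. Active indices satisfy $|j|\le J$. The inactive terms sum to $O(M_k/R)$ on $|w_k|/2\le|w|\le2|w_k|$.

Suppose there are at most two active indices. Since $\psi(w_k)=0$, there are exactly two, say $i<j$, and $(a_j/a_i)w_k^{j-i}=-1+O(1/R)$ for both $k$. Thus $w_2/w_1=1+O(\theta+1/R)$. On $[w_1,w_2]$ we then have
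$$(\psi/w^i)'=(j-i)a_jw_1^{j-i-1}\bigl(1+O(\theta+1/R)\bigr).$$
This has nonzero average, contradicting the presence of two zeros.

So there are three active indices. For each of them, choose $c_j$ on both lists, between $a_j(f)$ and $a_j(g)$. Then $|a_j|\asymp|a_j(u)-c_j|$ for some $u\in\{f,g\}$. Two active indices $i,j$ have the same $u$. Since both are active, $|a_i|\rho^i/(|a_j|\rho^j)\in[1/R,R]$ for some $\rho$ between $|w_1|$ and $|w_2|$. Hence $\rho^d$ is comparable to a radius of $u$. ∎

Fix a constant $\Lambda\ge20$ that is much larger than $\Lambda_0/\theta$.

## 4. Rigid sets

Suppose Proposition 5 fails along a sequence $n\to\infty$. We pass to subsequences freely and always assume $n$ is large.

For nonempty $P\subset E$, let $a(P)$ and $b(P)$ be the numbers of arcs of $F$ and $G$ used by $P$. Let $p(P)$ be the number of pieces used, and let $\deg_Pu$ be the number of contacts of $P$ on the arc $u$. Define
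$$\Phi(P)=K(a(P)b(P))^{2/3}+p(P),\qquad \varrho_\varepsilon(P)=\frac{|P|^{1-\varepsilon}}{\Phi(P)}.$$
The function $\Phi$ is monotone. Since $|E|=O(n^2)$, for a small fixed $\varepsilon\le\delta/5$ we have
$$\varrho_\varepsilon(E)\ge n^{2\varepsilon}.\tag{2}$$

Call $P$ *$\varepsilon$-rigid* if $\varrho_\varepsilon(P)\ge n^\varepsilon$ and no subset has larger $\varrho_\varepsilon$. The results of this section hold for every fixed $\varepsilon\in(0,1)$, and also with $F$ and $G$ interchanged.

Let $P$ be $\varepsilon$-rigid, and abbreviate $a=a(P)$, $b=b(P)$. Then $a+b\le\Phi(P)\le n^{-\varepsilon}|P|$ and $|P|\lesssim ab$. Consequently $a,b\gtrsim n^\varepsilon$, and every degree is $O(n^{-\varepsilon}|P|)$.

For disjoint $E_i\subset P$ with $|E_i|\le|P|/t$, rigidity gives
$$\sum_i|E_i|\le t^{-\varepsilon}|P|\,\frac{\sum_i\Phi(E_i)}{\Phi(P)}.\tag{3}$$
If every arc occurs in at most $R$ of the $E_i$, Hölder's inequality gives $\sum\Phi(E_i)\le R^2\Phi(P)$. In that case
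$$\sum_i|E_i|\le R^2t^{-\varepsilon}|P|.\tag{4}$$

We use the sampling form of planar cuttings [HW, CEGSW]. Take finitely many graphs of real tame functions, no two overlapping, a probability measure on them, and $r\ge2$. There is a sample $\Sigma$ of $O(r\log r)$ graphs whose vertical decomposition has $O(r^2\log^2r)$ open cells, each met by graphs of total measure at most $1/r$. A graph meets a cell in $O(1)$ intervals. We include among the vertical *walls* the full vertical lines at the endpoints of the domains of the sample.

**Lemma 8 (splitting).** *Suppose $r^2a\le\Phi(P)$. Attach a graph and a strictly monotone function $\pi_f$ to each $f\in F$ used by $P$. Take a cutting of these graphs for the measure $\frac12(1/a+\deg_Pf/|P|)$.*

*Suppose each $e\in Y\subset P$ is assigned to a cell containing the point with abscissa $\pi_{f_e}(x_e)$ on the graph attached to $f_e$. If the contacts on each $g$ are assigned to at most $R$ cells, then $|Y|\lesssim Rr^{-\varepsilon/2}|P|$.*

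*Proof.* The set $Y_\Delta$ assigned to a cell $\Delta$ has $a(Y_\Delta)\le2a/r$ and $|Y_\Delta|\le2|P|/r$. Also $\sum b(Y_\Delta)\le Rb$. By Hölder's inequality,
$$\sum_\Delta(a(Y_\Delta)b(Y_\Delta))^{2/3}\lesssim(Rab\log r)^{2/3}.$$
Along each $f$, the cells occupy disjoint intervals, $O(1)$ per cell. Two families of disjoint intervals have at most as many intersecting pairs as they have members in total. Hence
$$\sum_\Delta p(Y_\Delta)\lesssim Rp(P)+ar\log^2r.$$
Thus $\sum\Phi(Y_\Delta)\lesssim R\log r\cdot\Phi(P)$, and (3) applies. ∎

A family $\mathcal W$ of disjoint bounded intervals is *regular* if each $\Lambda W$ meets $O(1)$ of the intervals $\Lambda W'$, $W'\in\mathcal W$.

**Lemma 9 (concentration).** *There is a constant $C_1$ with the following property. Let $R\ge\log n$ and $R^{C_1}\le\min\{n^\varepsilon,\Phi(P)/a\}$. Give each $g$ a list of at most $R$ members of a regular family. Suppose each $e\in Y\subset P$ has $I_e\subset W_e$ for some $W_e$ on the list of $g_e$. Then, after deleting at most $|P|/R$ contacts from $Y$, at most $R^{C_1}$ distinct intervals $W_e$ remain.*

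*Proof.* Put $r=R^{6/\varepsilon}$, and take the cutting of Lemma 8 for the graphs of the arcs $f$ themselves. Delete the $O(|P|/R^2)$ contacts on sample arcs. For $f\notin\Sigma$, let $S_f$ consist of the abscissae of all walls, the endpoints of $\operatorname{dom}f$, and the real parts of the zeros of $f-s$ for $s\in\Sigma$. Then $|S_f|\le r^3$.

Let $Y_1$ consist of the contacts with $\Lambda W_e\cap S_{f_e}=\emptyset$. For these, the graph of $f_e$ on $\Lambda W_e$ lies in one cell. Assign $e$ to that cell.

Suppose two such arcs $f,f'$, with the same $W$, lie in different cells. Some $s\in\Sigma$ lies between them. The functions $f-s$ and $s-f'$ have the same sign and no zeros over $\Lambda W$. By Lemma 3(a), their sum has no zero in the disc with diameter $\Lambda_0W$. Lemma 6 therefore shows that each pair $(g,W)$ uses fewer than $N_0$ cells. By Lemma 8, $|Y_1|\lesssim|P|/R^2$. Delete $Y_1$.

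Group the remaining contacts by $W_e$. Every arc occurs in $O(r^3)$ groups. Put $t=(r^6R^2)^{1/\varepsilon}$. By (4), groups of size at most $|P|/t$ contain $O(|P|/R^2)$ contacts. Delete them. At most $t$ groups remain. ∎

**Lemma 10 (spreading).** *There are constants $c_2>0$ and $C_2\ge1$ such that every $\varepsilon$-rigid $P$ has the following properties.*

*(a) $\Phi(P)\ge n^{c_2}\max(a,b)$.*

*(b) Let $\log n\le k\le n^{c_2}$, and let $S_0\subset\mathbb R$ have at most $k+1$ points. There are $P^\circ\subset P$ with $|P^\circ|\ge|P|/2$ and intervals $W_e\supset I_e$ for $e\in P^\circ$, at most $k^{C_2}$ of them distinct, such that $\Lambda W_e\subset(\operatorname{dom}f_e\cap\operatorname{dom}g_e)\setminus S_0$. Moreover, for every arc $u$ and every $z\in\mathbb R$,*
$$\#\{e\in P^\circ\text{ on }u:\ z\in\Lambda W_e\}\le\deg_P(u)/k.\tag{5}$$

*Proof.* Assume $b\le a$. Then $\Phi(P)/b\ge b^{1/3}\gtrsim n^{\varepsilon/3}$, so Lemma 9 is available for lists on $F$.

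*Step 1: spreading along $F$.* Let $\log n\le k\le n^c$, where $c$ is a small constant, and put $t=k^{2C_1+2}$. Choose $S\supset S_0$ of size $O(t)$ so that each component of $\mathbb R\setminus S$ contains $x_e$ for at most $|P|/t$ contacts of $P$. Let $\mathcal W$ be the family of maximal half-open dyadic intervals $W$ with $2\Lambda W\cap S=\emptyset$. We have $|W|\asymp\operatorname{dist}(x,S)$ for $x\in\Lambda W$, so $\mathcal W$ is regular.

Delete the contacts whose intervals contain a point of $S$ or a midpoint of consecutive points of $S$. Apply Lemma 7 at every point of $S$, using for each remaining contact the nearest such point. This gives each arc a list of $O(t\log^2n)\le t^2$ members of $\mathcal W$, such that each $I_e$ meets an interval $W_e$ on the list of $f_e$ or $g_e$. Delete $e$ if $I_e$ contains an endpoint of $W_e$. Since $P$ is a packing, we have deleted $O(t^2(a+b))\le|P|/k^2$ contacts. The remaining ones satisfy $I_e\subset W_e$.

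Apply Lemma 9, with $R=t^2$, to the contacts for which $W_e$ is on the list of $f_e$. After the deletion it prescribes, these contacts use $k^{O(1)}$ intervals in total. So each $g$ now uses $k^{O(1)}$ intervals. These exponents do not depend on $c$.

Call $(f,W)$ *heavy* if it carries at least $\deg_P(f)/k^2$ contacts. Each $f$ has at most $k^2$ heavy intervals. By Lemma 9 with $R=k^2$, heavy pairs carry at most
$$|P|/k^2+k^{2C_1}|P|/t=2|P|/k^2$$
contacts. Delete them. By regularity, (5) now holds for $u\in F$. In total we have deleted $O(|P|/k^2)$ contacts.

*Step 2: proof of (a).* Use Step 1 with $k=n^c$, and put $m=k^{1/3}$. Suppose $\Phi(P)<ma$. Then at least $a/2$ arcs of $F$ have between $1$ and $2m$ pieces used by $P$.

Every used piece carries at least $|P|/\Phi(P)$ contacts. Indeed, deleting its $d$ contacts lowers $\Phi$ by at least $1$, so rigidity gives $1-d/|P|\le1-1/\Phi(P)$. These arcs therefore carry a set $P_1$ of at least $|P|/(2m)$ contacts, and Step 1 deletes only $o(|P_1|)$ of them.

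Discard $e\in P_1$ if $\Lambda W_e$ contains an endpoint of its piece of $f_e$. By (5), this removes at most a fraction $4m/k$ of $P_1$. Call a remaining contact *lonely* if $\Lambda W_e$ meets $\Lambda W_{e'}$ for every remaining $e'$ on that piece. The dilated intervals of the lonely contacts on one piece have a common point. By (5), lonely contacts form at most a fraction $2m/k$ of $P_1$.

So there are at least $|P|/(4m)$ ordered pairs $(e,e')$ on a common piece of $F$ such that $\Lambda W_e$ and $\Lambda W_{e'}$ are disjoint and lie in that piece. From $K(ab)^{2/3}<ma$ we get
$$|P|\ge n^\varepsilon a\ge n^\varepsilon Kb^2/k.$$
The data $(g_e,W_e,g_{e'},W_{e'},\text{colour of }f_e)$ take at most $Kb^2k^{O(1)}$ values. For small $c$, one value $(g,W,g',W',\cdot)$ therefore occurs for at least $n^{\varepsilon/2}$ distinct arcs $f$.

By Ramsey's theorem and Lemma 6, the difference of two of these arcs has a zero in each of the discs with diameters $\Lambda_0W$ and $\Lambda_0W'$. These zeros lie in $\Diamond(\Lambda W)$ and $\Diamond(\Lambda W')$, so they are distinct. The convex hull of $\Lambda W\cup\Lambda W'$ then gives an uncut contact between arcs of the same colour. This contradiction shows that $\Phi(P)\ge n^{c/3}a$.

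*Step 3: proof of (b).* Choose $c_2$ much smaller than $c$. By Step 2, Lemma 9 is now available for lists on $G$ as well. Carry out Step 1 on both sides. Finally, delete the contacts for which $\Lambda W_e$ contains an endpoint of either domain. By (5), there are at most $4|P|/k$ of these. ∎

## 5. Towers

A *tower of height $H$* is a rooted tree of $\varepsilon$-rigid sets, with levels $0,\dots,H$ and root $P_0$. The children of a node are disjoint subsets of it, and each node has an associated interval. The tower comes with a set $X$ of contacts lying in level-$H$ nodes. For $e\in X$, let $W_i(e)$ be the interval of its level-$i$ node, and put $\ell_i(e)=|W_i(e)|$.

We require the following, for parameters $Q,A$ and some $\gamma>0$ independent of $n$.

- **(T1)** $|X|\ge\gamma|P_0|$ and $n^\gamma\le Q\le n^{\varepsilon/H}$. Each child has at least $Q^{-A}$ times the size of its parent.
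- **(T2)** For $e\in X$, we have $I_e\subset W_H(e)$, $\Lambda W_{i+1}(e)\subset W_i(e)$ and $\ell_{i+1}(e)\le\ell_i(e)/Q$. Both arcs of $e$ are defined on $\Lambda W_0$.
- **(T3)** Let $P$ be a level-$i$ node, $j>i$, $u$ an arc, and $z\in\mathbb R$. At most $Q^{i-j}\deg_Pu$ contacts $e\in X\cap P$ on $u$ have $z\in\Lambda W_j(e)$.
- **(T4)** There are an integer $2\le q=O_D(1)$ and real numbers $c_e\ne0$ such that, uniformly for $e\in X$, $x\in W_0$ and $0\le m\le q$,
$$h_e^{(m)}(x)=\frac{d^m}{dx^m}\,c_e(x-x_e)^q+o\bigl(|c_e|\max\{|x-x_e|,\ell_H(e)\}^{q-m}\bigr).$$

**Lemma 11.** *There is $A=A(D,\varepsilon)$ such that towers of every fixed height $H$ exist with this value of $A$.*

It is essential that $A$ does not depend on $H$.

*Proof.* Let $H'$ be a large constant multiple of $H+3$. Put
$$M=(H')^{H'+1},\qquad c=\min\{c_2,\varepsilon/(2C_2)\},\qquad k=\lfloor n^{c/M}\rfloor.$$
We first construct a tree of depth $M$. Its root maximizes $\varrho_\varepsilon$ among subsets of $E$, and its interval is any bounded interval containing all the $I_e$.

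Given a node $P$ with interval $W$, apply Lemma 10(b), taking for $S_0$ the $k+1$ points that divide $W$ into $k$ equal parts. Group $P^\circ$ by $W_e$. From each group repeatedly remove a subset maximizing $\varrho_\varepsilon$, as long as at least $|P|/(4k^{C_2})$ contacts of the group remain. The removed sets, with the intervals of their groups, are the children of $P$.

The children cover at least a quarter of $P$, and each has $\varrho_\varepsilon\ge\varrho_\varepsilon(P)/(4k^{C_2})$. By (2), all nodes down to depth $M$ are $\varepsilon$-rigid. The leaves cover at least a fraction $4^{-M}$ of the root. Below the root, (T2) holds with $k$ in place of $Q$. So does (T3), by iterating (5).

Along a root-to-leaf path, the numbers $\log_k(|P_i|/|P_{i+1}|)$ are nonnegative and have average at most $A_0=3/c$. Divide them into $H'$ equal blocks. If one block has average greater than $2A_0$, another has average at least $A_0/(H'-1)$ below the overall average. Pass to that block and repeat. This happens fewer than $H'$ times. We thus find $H'$ consecutive blocks of a common length $l$, each with average at most $A=2A_0$.

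The same blocks work for a constant fraction of the contacts in the leaves. Keep those contacts and the nodes containing them, keep only the levels at block boundaries, and set $Q=k^l$.

The number of zeros of $h_e$ in $\mathbb D(x_e,\ell_i(e))$ is non-increasing in $i$ and lies between $2$ and $O_D(1)$. It therefore has a constant value $q$ on $H+3$ consecutive levels below the original root. Fix $q$ and these levels by pigeonholing, and renumber the levels $-1,\dots,H+1$. Then
$$h_e(z)=U(z)\prod_{j=1}^q(z-z_j),\qquad |z_j-x_e|\le\ell_H(e)/Q,$$
where $U$ has no zeros in $\mathbb D(x_e,\ell_{-1}(e))$.

Put $c_e=U(x_e)$, which is real. By Lemma 3(a), $U=(1+o(1))c_e$ on $\mathbb D(x_e,3\ell_0(e))$. This gives the estimate in (T4) for $m=0$ throughout that disc, and Cauchy's estimates give it for the derivatives.

Finally, take as root a level-$0$ node in which the retained contacts form a constant fraction. Let $X$ be these contacts, and keep only the nodes that meet $X$. ∎

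**Lemma 12 (clustering).** *There is an integer $C_3=C_3(D,A)$ with the following property. Let $P$ be a level-$i$ node of a tower, let $i+2\le j\le H$, and let $Y\subset X\cap P$ satisfy $|Y|\ge n^{-o(1)}|P|$. Then there are a level-$j$ node $P'$, a set $Y'\subset Y\cap P'$, and an arc $\phi\in F$ used by $X$, such that $|Y'|\ge Q^{-C_3(j-i)}|P|$ and*
$$|f_e-\phi|\lesssim|c_e|\ell_j^q\quad\text{on }\mathbb D(x',\ell_{j-1})\qquad(e\in Y').\tag{6}$$
*Here $x'$ is the centre of the interval of $P'$, and $\ell_j,\ell_{j-1}$ are the interval lengths of $P'$ and its parent.*

*Proof.* In each level-$j$ node $P'\subset P$, form median lists for the values of the arcs at its centre $x'$. Group the contacts of $Y\cap P'$ by a common list element $y$ between $f_e(x')$ and $g_e(x')$. By (4), groups of size at most $|P'|/Q$ contain $O(Q^{-\varepsilon}\log^2n)|P'|$ contacts. Delete these groups. We still have $|Y|\ge n^{-o(1)}|P|$, and at most $R=Q^{A(j-i)+1}$ groups remain in total.

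Let $m$ be a constant greater than the number of zeros of any difference of two distinct arcs. Choose $f\in F$ with probability $\mu(f)=\deg_P(f)/|P|$, and then choose $m$ independent uniform contacts of $P$ on $f$. By Jensen's inequality, all of them lie in $Y$ with probability at least $n^{-o(1)}$.

If two closed intervals meet, one contains the left endpoint of the other. So by (T3), the probability that all $m$ contacts lie in $Y$ and two of their intervals $\Lambda W_{j-1}$ meet is at most $m^2/Q$.

Put $\beta=R^{-m-1}$. It follows that there are groups $Y_1,\dots,Y_m$, with pairwise disjoint intervals $\Lambda W_{j-1}$, such that
$$\sum_f\mu(f)\prod_{l=1}^m\frac{\deg_{Y_l}f}{\deg_Pf}\ge2\beta.$$
The set $F_1$ of arcs for which all $m$ factors are at least $\beta$ has $\mu(F_1)\ge\beta$.

For distinct $f,\phi\in F_1$, the difference $f-\phi$ has no zero over at least one of the $m$ intervals. By pigeonholing and symmetry between $f$ and $\phi$, we can fix a group $Y_l$, with data $(x',y)$, and an arc $\phi\in F_1$, so that a set of $f\in F_1$ of measure at least $\beta/(2m)$ satisfies both of the following:

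- $f=\phi$, or $f-\phi$ has no zero over the $l$-th interval;
- $|\phi(x')-y|\le|f(x')-y|$.

Let $Y'$ be the contacts of $Y_l$ on these arcs. Then $|Y'|\ge\beta^2|P|/(2m)$. For $e\in Y'$, (T4) gives
$$|f_e(x')-\phi(x')|\le2|h_e(x')|\lesssim|c_e|\ell_j^q.$$
Lemma 3(a) now gives (6). ∎

## 6. The intervals shrink very fast

**Lemma 13.** *Let $s=\lceil4C_3/\varepsilon\rceil+1$, and take a tower of height $H\ge4C_3$. For every fixed positive integer $L$ and every $2\le i\le H-s$, all but $o(|X|)$ contacts of $X$ satisfy*
$$\ell_{i+s}\le\ell_i(\ell_i/\ell_{i-1})^L.\tag{7}$$

*Proof.* Otherwise, along a subsequence, the contacts violating (7) form a constant fraction of some level-$(i-2)$ node. Apply Lemma 12 to them with $j=i$, obtaining $P'$, $Y'$ and $\phi$. Let $P^*$ maximize $\varrho_{\varepsilon/2}$ among subsets of $Y'$. Since $P'$ is $\varepsilon$-rigid,
$$\varrho_\varepsilon(P')|P^*|^{\varepsilon/2}\ge\varrho_{\varepsilon/2}(P^*)\ge Q^{-2C_3}\varrho_\varepsilon(P')|P'|^{\varepsilon/2}.$$
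Hence $P^*$ is $(\varepsilon/2)$-rigid and $|P^*|\ge Q^{1-s}|P'|$.

Call $Y\subset P^*$ *large* if $|Y|\ge|P^*|/\log^{O(1)}n$. In this proof, exponents of $\log n$ may depend on $L$. Property (T3) has the following consequence.

**(∗)** Mark $\log^{O(1)}n$ real points for each arc. Then the contacts $e\in P^*$ for which $\Lambda W_{i+s}(e)$ contains a marked point of $f_e$ or $g_e$ number at most $Q^{-1/2}|P^*|$.

Let $W_i$ be the interval of $P'$, and put $\eta=\ell_i/\ell_{i-1}=o(1)$. Let $V$ be the interior of $9W_i$. For an arc $u$ used by $P^*$, put $\tilde u=(u-\phi)^{(q-2)}$ on $V$. Write $\kappa_e=q!\,c_e$. By (6), Cauchy's estimate and (T4), every $e=(f,g,I_e)\in P^*$ satisfies
$$|\tilde f''|\lesssim\eta^2|\kappa_e|,\qquad \tilde g''=(1+o(1))\kappa_e\quad\text{on }V,\tag{8}$$
$$(\tilde g-\tilde f)(x_e)=o(|\kappa_e|\ell_H(e)^2),\qquad(\tilde g-\tilde f)'(x_e)=o(|\kappa_e|\ell_H(e)).\tag{9}$$

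**Claim.** *Suppose the intervals $I_e$ of a large set $Y$ lie in an interval $J$ with $|J|\le\ell_i$. Then those of a large subset lie in an interval of length $\eta^{1/2}|J|$.*

We prove the claim by turning each $f$ into a point and each $g$ into a dual curve. Fix $x_J\in J\cap W_i$, and let $y=\xi_fx-\zeta_f$ be the tangent line to $\tilde f$ at $x_J$. Let $\chi_g$ be the inverse of $\tilde g'$, and define the Legendre transform
$$g^*(\xi)=\xi\chi_g(\xi)-\tilde g(\chi_g(\xi)).$$
It is tame, and $(g^*)'=\chi_g$.

For $e=(f,g,I_e)\in Y$, put $\lambda_e=\max\{\eta^{1/2}|J|,\ell_H(e)\}$. By (8) and (9),
$$\tilde g'(x_e)=\xi_f+o(|\kappa_e|\lambda_e),\qquad\tilde g(x_e)=\xi_fx_e-\zeta_f+o(|\kappa_e|\lambda_e^2).$$
Consequently
$$\chi_g(\xi_f)=x_e+o(\lambda_e),\qquad g^*(\xi_f)=\zeta_f+o(|\kappa_e|\lambda_e^2).\tag{10}$$
Add tiny constants to the functions $g^*$, preserving (10), so that no two graphs overlap. Take the cutting of Lemma 8 for these graphs and the set $P^*$, with $F$ and $G$ interchanged, and with $r$ a sufficiently large power of $\log n$. Lemma 10(a) permits this. Discard the $o(|Y|)$ contacts on sample arcs.

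Define two kinds of marked sets, each of size at most $r^3$, using $\chi$ only where it is defined:

- $S_f$ consists of the points $\chi_\sigma(\xi_f)$ for $\sigma\in\Sigma$;
- $S_g$ is the image under $\chi_g$ of the wall abscissae and of the real parts of the points of $Z(g^*-\sigma^*)$ for $\sigma\in\Sigma$.

Suppose $\operatorname{dist}(x_e,S_f\cup S_g)>\lambda_e$. The interval
$$\Xi=[\xi_f-|\kappa_e|\lambda_e/2,\ \xi_f+|\kappa_e|\lambda_e/2]$$
contains $\tilde g'(x_e)$ and lies in $\tilde g'([x_e-\lambda_e,x_e+\lambda_e])$. So no wall and no point of any $Z(g^*-\sigma^*)$ lies over $\Xi$. In particular, the graph of $g^*$ on $\Xi$ lies in one cell.

That cell contains $(\xi_f,\zeta_f)$. Otherwise some $\sigma^*(\xi_f)$ lies weakly between $\zeta_f$ and $g^*(\xi_f)$, so $u=g^*-\sigma^*$ satisfies $u(\xi_f)=o(|\kappa_e|\lambda_e^2)$. The function $u$ continues without zeros to the disc with diameter $\Xi$. Lemma 3(a) gives $u'(\xi_f)=o(\lambda_e)$. By (10), $\chi_\sigma(\xi_f)=x_e+o(\lambda_e)$, contrary to the assumed distance from $S_f$.

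Thus Lemma 8 applies to these contacts, with $R=1$ and $\pi_g=\tilde g'$. They number $o(|Y|)$. So almost every $e\in Y$ has $\operatorname{dist}(x_e,S_f\cup S_g)\le\lambda_e$. By (∗), only $o(|Y|)$ contacts have this distance at most $\ell_H(e)$. Almost all of them therefore have distance at most $\eta^{1/2}|J|$.

Partition $\mathbb R$ into intervals of length $\eta^{1/2}|J|$. For each arc $u$, list the $O(r^3)$ intervals within that distance of $S_u$. Discard the $O(r^3(a(P^*)+b(P^*)))=o(|Y|)$ contacts whose interval contains an endpoint of an interval listed for one of its arcs. For at least $|Y|/3$ contacts, $I_e$ lies in a listed interval, with the list always on the same side, $F$ or $G$. Apply Lemma 9, with $R$ a sufficiently large power of $\log n$, and take the most popular interval. This proves the claim.

Starting with $Y=P^*$ and $J=W_i$, apply the claim $2L$ times. We obtain a large set in an interval $J$ of length $\eta^L\ell_i$. Each of its contacts violates (7), so $|J|<\ell_{i+s}(e)$ and $J\subset\Lambda W_{i+s}(e)$. This contradicts (∗). ∎

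**Corollary 14.** *For all fixed positive integers $H$ and $L$ there is a tower of height $H$, with the same $A$, in which, after rescaling $x$,*
$$\ell_0=1,\qquad\ell_{i+1}(e)\le\ell_i(e)^L\quad(e\in X,\ 0\le i<H).\tag{11}$$

*Proof.* Start with a tower of height $H_1=sH+1$. Apply Lemma 13 with $LH_1$ in place of $L$, and delete all exceptional contacts from $X$. For $2\le t\le H_1-s$, some $2\le i\le t$ has $\log(\ell_{i-1}/\ell_i)\ge\log(\ell_1/\ell_t)/H_1$. Hence
$$\ell_{t+s}/\ell_1\le(\ell_t/\ell_1)^L.$$
Take as root a level-$1$ node in which $X$ forms a constant fraction. Keep the levels $1,1+s,\dots,1+sH$, replace $Q$ by $Q^s$, and rescale. ∎

## 7. Proof of Proposition 5

Set
$$t=2C_3+1,\qquad w=3C_3(t+1)+2,\qquad\nu=2(w+1),\qquad H=w+1+\nu(t+1).$$
Take a tower from Corollary 14, with $L$ sufficiently large in terms of $D$. Let $\|\cdot\|$ be the supremum norm on the disc of radius $2$ about the centre of $W_0$.

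By Lemma 3(b), conclusion (6) of Lemma 12 implies $\|f_e-\phi\|\lesssim|c_e|\ell_j^q\ell_{j-1}^{-O_D(1)}$. Since $q\ge2$, (11) gives
$$\|f_e-f_{e'}\|=o\bigl(\max\{|c_e|,|c_{e'}|\}\,\ell_j\bigr)\qquad(e,e'\in Y').\tag{12}$$

On the set of arcs of $F$ used by $X$, define
$$\mu(f)=\frac{\deg_{P_0}f}{|P_0|},\qquad B_j(e)=\{f:\ \|f-f_e\|\le|c_e|\ell_j(e)\}.$$
We will obtain incompatible bounds for the measures of these balls.

**Step 1: few arcs in a ball meet its centre near a typical contact.** All but $o(|X|)$ contacts $e\in X$ satisfy, for every ball $B$ centred at $f_e$,
$$\mu\{f\in B\setminus\{f_e\}:\ f-f_e\text{ has a zero over }\Lambda W_w(e)\}\le Q^{1-w}\mu(B).\tag{13}$$
Indeed, fix the centre $f_0$ and the ball $B$. Each $f-f_0$ has $O(1)$ zeros. By (T3), the sum of the left side over the contacts on $f_0$ is $O(Q^{-w}\mu(B)\deg_{P_0}f_0)$. At the cost of a factor $2$, it suffices to test the largest ball in each of $O(\log n)$ dyadic ranges of measure. By Markov's inequality, (13) fails for $O(Q^{-1}\log n)|P_0|$ contacts.

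By pigeonholing, there are $Y\subset X$ with $|Y|\ge n^{-o(1)}|P_0|$ and numbers $m_j\le1$ such that every $e\in Y$ satisfies (13) and
$$m_j\le\mu(B_j(e))\le2m_j\qquad(0\le j\le H).$$

**Step 2: a lower bound.** Apply Lemma 12 to $Y$ with levels $0$ and $H$. Choose $e\in Y'$ with $|c_e|$ largest. By (12), $B_H(e)$ contains $f_{e'}$ for every $e'\in Y'$. Therefore
$$2m_H\ge Q^{-C_3H}.\tag{14}$$

**Step 3: an upper bound.** Let $w<j\le H-t-1$. Some level-$(j-2)$ node contains at least a fraction $n^{-o(1)}$ of its contacts in $Y$. Applying Lemma 12 there gives a level-$j$ node $P'$ and a set $Y'\subset Y\cap P'$ satisfying (12), with $|Y'|\ge Q^{-2C_3}|P'|$.

Some $g\in G$ carries more than $Q^{-t}\deg_{P'}g$ contacts of $Y'$. Among these, choose $e$ with $\ell_H(e)$ smallest. By (T3), another of them, $e'$, has $x_e\notin\Lambda W_{j+t}(e')$. Thus $d=|x_e-x_{e'}|$ satisfies
$$\ell_H(e)\le\ell_H(e')\le\ell_{j+t}(e')\le d\le\ell_j.$$
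We have $h_e-h_{e'}=f_{e'}-f_e$. Comparing $q$-th derivatives, using (T4) and (12), gives $c_{e'}=(1+o(1))c_e$.

Take any $f\in B_{j+t+1}(e')$. By (11),
$$\|f-f_{e'}\|\le|c_{e'}|d^L=o(|c_e|d^q).$$
Together with (12), this shows that $f\in B_j(e)$. By (T4), the function
$$u=f-f_e=(f-f_{e'})+h_e-h_{e'}$$
satisfies
$$|u(x_e)|\lesssim|c_e|d^q,\qquad|u'(x_e)|\gtrsim|c_e|d^{q-1}.$$
So $f\ne f_e$, and by Lemma 3(a), $u$ has a zero within $O(d)$ of $x_e$. Since $d\le\ell_w(e)/Q$, this zero lies over $\Lambda W_w(e)$.

The whole ball $B_{j+t+1}(e')$ is therefore counted on the left side of (13) when $B=B_j(e)$. Hence
$$m_{j+t+1}\le2Q^{1-w}m_j\le Q^{-3C_3(t+1)}m_j.$$
Apply this $\nu$ times, starting from $j=w+1$. Since $\nu(t+1)\ge2H/3$, we obtain $m_H\le Q^{-2C_3H}$. This contradicts (14).

Proposition 5 follows, and with it Theorems 4 and 1. ∎

## 8. Proof of Corollary 2

Theorem 1 gives $N=O(n^{4/3+\varepsilon})$ pseudo-segments with $O(n^2)$ crossings, and $O(n^{4/3+\varepsilon})$ removed points, counted separately on each curve.

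For part 1, follow Székely [Sz] and join consecutive incident points along each pseudo-segment. This gives a simple graph on $m$ vertices, drawn with $O(n^2)$ crossings. By the crossing lemma it has $O(m^{2/3}n^{2/3}+m)$ edges. The number of incidences exceeds the number of edges by $O(n^{4/3+\varepsilon})$.

For part 2, a point of tangency must have been removed from one of its two curves, and that curve determines the tangent line.

For part 3, no rotation is needed, so the pieces are $x$-monotone. Chan [Ch, Theorems 2.1 and 3.3] showed that $N$ such pseudo-segments can be cut into $N'=O(N\log N)$ extendible ones, and that a level of $N'$ extendible pseudo-segments with $O(n^2)$ crossings has complexity $O(N'+(N')^{2/3}n^{2/3})$. Substituting our bound on $N$ gives $O(n^{14/9+\varepsilon})$. ∎
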